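\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Theorem}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Remark}[Def]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calX}{\mathcal{X}}

\begin{document}

\title[Viscous shocks under perturbations with bounded primitive]{On stability of viscous shock waves under perturbations with bounded primitive}
\author{Claude}
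\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that spectrally stable Lax shocks of general hyperbolic--parabolic systems are asymptotically orbitally stable under small perturbations with a uniformly small primitive. Neither decay nor periodicity is assumed, and the full compressible Navier--Stokes system is covered. The proof rests on a Carleson measure estimate in hyperbolic scaling. We also show that the condition on the primitive is optimal up to a power of a logarithm.
\end{abstract}

\maketitle

\section{Introduction}

Mascia and Zumbrun proved in \cite{MZ1,MZ2} that a viscous Lax shock of a hyperbolic--parabolic system of conservation laws is nonlinearly stable whenever it is spectrally stable in the sense of the Evans function. The shock may have any amplitude, but the perturbation has to be integrable. Spatial decay is also required in the earlier works \cite{MN,Go,Liu,SX,ZH}.

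Much less is known without decay. Asymptotically periodic perturbations are treated in \cite{XYY} for scalar laws, in \cite{HY} for isentropic gases, and in \cite{YY} for weak shocks of the full Navier--Stokes system. See also \cite{CZ} for quasi-periodic far fields of high frequency in an isentropic gas. In these works one subtracts a far field of known structure and estimates a localised remainder. For a scalar convex law, the recent preprint \cite{Sc} needs no such structure: if the perturbation has a bounded primitive, the solution approaches a shifted profile at the rate $t^{-1/2}$. To our knowledge, stability in this class has remained open for systems, even for weak shocks with identity viscosity. We prove it for small perturbations of spectrally stable Lax shocks of any amplitude, with physical or artificial viscosity.

The difficulty is that a bounded primitive gives only the decay $t^{-1/2}$, with no spatial localisation. The quadratic terms then have size $1/t$, and an iteration of Duhamel's formula does not close. For a single wave, one can remove them by the Cole--Hopf transform, as in the $L^\infty$ theory of wave trains \cite{dR}. There is no such transform for several coupled waves; this obstruction is pointed out for periodic waves in \cite[Section 6.1]{Al}. From three waves on, there are moreover resonant interactions \cite{MR}.

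Our argument has three ingredients. First, we control the square of the perturbation as a Carleson measure. This way of handling a critical quadratic term is due to Koch and Tataru \cite{KT}; see \cite{AF} for its formulation in tent spaces. Their boxes are parabolic. Ours are squares, since a box must contain waves of all speeds. Second, we obtain the Carleson bound from an exponential moment of the primitive of each wave. The self-interaction is absorbed by the dissipation, and the other interactions are estimated by the transversal interaction functional of Bianchini and Bressan \cite{BB}. The Carleson bound is what allows us to sum them over dyadic times. Third, conservation of mass determines the primitives of the outgoing waves from those of the incoming ones. Of the Green function bounds for the shock, we use only a local decay property.

\section{The stability theorem}\label{sec:main}

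Consider a system of $n$ conservation laws with smooth coefficients,
\begin{equation}\label{eq:CL}
\partial_tU+\partial_xF(U)=\partial_x(B(U)\partial_xU),\qquad B=\begin{pmatrix}0&0\\B_{21}&B_{22}\end{pmatrix},
\end{equation}
where $B_{22}$ is an $r\times r$ block, $1\le r\le n$, with spectrum in the open right half-plane. Let $\bar U(x)$ be a shock profile with limits $U_\pm$ at $\pm\infty$, made stationary by a change of frame. We make the usual assumptions, in a neighbourhood of the closure of its range.

\begin{enumerate}
\item[(H1)] After a smooth change of unknown $W=(W^I,W^{II})\in\R^{n-r}\times\R^r$ and multiplication by an invertible matrix, \eqref{eq:CL} reads
\[
A^0(W)W_t+A(W)W_x=(\tilde B(W)W_x)_x+(0,\tilde g(W)(W_x,W_x)).
\]
Here $A^0$ is symmetric, positive definite and block diagonal, $A_{11}$ and $A(W_\pm)$ are symmetric, and $\tilde B=\operatorname{diag}(0,\tilde b)$ with $\tilde b+\tilde b^{T}>0$.
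\item[(H2)] The eigenvalues of $A_{11}(A^0_{11})^{-1}$ are nonzero, of one sign and of constant multiplicity. This is void if $r=n$.
\item[(H3)] The eigenvalues of $F'(U_\pm)$ are simple and nonzero, and no eigenvector lies in $\ker B(U_\pm)$. The positive eigenvalues of $F'(U_-)$ and the negative ones of $F'(U_+)$ are $n+1$ in number.
\item[(H4)] The profile is locally unique up to translation. The only zero of its Evans function in $\operatorname{Re}\lambda\ge0$ is a simple zero at the origin.
\end{enumerate}

Thus $\bar U$ is a pure Lax profile satisfying the hypotheses of \cite{MZ1}, as restated in \cite{HRZ,RZ}. We recall two consequences. There is $\theta>0$ such that $\bar U-U_\pm$ and its derivatives are $O(e^{-\theta|x|})$ at $\pm\infty$. Moreover, the Liu--Majda condition holds \cite[Remark 3]{HRZ}: the vector $U_+-U_-$, the eigenvectors of $F'(U_+)$ with positive eigenvalue, and those of $F'(U_-)$ with negative eigenvalue form a basis of $\R^n$.

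\begin{Def}
Set $\|h\|_{H^s_{\ul}}=\sup_y\|h\|_{H^s(y,y+1)}$. The space $\calX$ consists of all $h:\R\to\R^n$ with
\[
\|h\|_{\calX}:=\|h\|_{H^{11}_{\ul}}+\sup_{x<y}\Big|\int_x^yh\Big|<\infty.
\]
\end{Def}

\begin{Remark}
(i) The absolute value is outside the integral. The space $\calX$ contains $L^1\cap H^{11}_{\ul}$, smooth periodic functions of mean zero, and the derivative of every function in $H^{12}_{\ul}$. We have not tried to lower the number of derivatives.

(ii) Conditions (H1)--(H3) hold for shocks of the isentropic and of the heat conducting Navier--Stokes equations of an ideal gas. Condition (H4) holds for their weak shocks, so that the theorem below is unconditional for these. See \cite{HuZ} and \cite[Section 1]{RZ}.
\end{Remark}

\begin{Theorem}\label{thm:main}
Assume (H1)--(H4) and let $\sigma>0$. There exist $\eps_0,C>0$ such that, if $\|u_0\|_{\calX}\le\eps\le\eps_0$, then the solution $U$ of \eqref{eq:CL} with data $\bar U+u_0$ is global. Moreover, there is a $C^1$ function $\delta$ such that $u(t,x):=U(t,x+\delta(t))-\bar U(x)$ satisfies
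\begin{gather}
\|u(t)\|_{H^{11}_{\ul}}+|\dot\delta(t)|\le C\eps(1+t)^{-\frac12+\sigma},\qquad|\delta(t)|\le C\eps\log(2+t),\label{eq:main1}\\
\sup_{R\ge1,\ y\in\R}\ \frac1R\int_0^R\int_{y-R}^{y+R}|u|^2\,dxdt\le C\eps^2.\label{eq:main2}
\end{gather}
\end{Theorem}

We write $\jb{x}=(1+x^2)^{1/2}$ and, pointwise, $|h|_k=\sum_{i\le k}|\partial_x^ih|$. For a family of operators $\calT(t)$, we set $(\calT\star h)(t)=\int_0^t\calT(t-s)h(s)\,ds$. We fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi(x)+\chi(-x)=1$. Implicit constants may depend on the system, the profile and $\sigma$, but not on $\eps$ or on the time interval.

\begin{proof}
We may assume $\sigma\le1/100$. The proof is a reduction to a system of scalar equations, studied in Section \ref{sec:model}. It uses three lemmas proved in Section \ref{sec:tech}.

\smallskip
\noindent\textbf{Step 1} (The perturbation equation).
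We use the classical local theory \cite{Kaw}, in uniformly local spaces as in \cite{Kato}. It gives a unique solution, bounded in $H^{11}_{\ul}$ and hence continuous in $C_b^{10}$, which continues as long as it stays close in $H^{11}_{\ul}$ to a translate of $\bar U$. We locate the shock by a localised phase condition (cf.\ \cite{Z}). Fix $\vartheta\in C_c^\infty(\R;\R^n)$ with $\int\vartheta\cdot\bar U'=1$, and determine $\delta(t)$ from $\int\vartheta\cdot u(t)=0$ by the implicit function theorem. Then $|\delta(0)|+\|u(0)\|_{\calX}\lesssim\eps$, and
\begin{equation}\label{eq:pert}
\partial_tu-Lu=\partial_xN+\dot\delta\,\bar U',\qquad Lu=\partial_x\big(B(\bar U)u_x+(B'(\bar U)u)\bar U'-F'(\bar U)u\big).
\end{equation}
The term $N$ is at least quadratic in $(u,u_x,\dot\delta)$. For $x\ge-1$,
\begin{equation}\label{eq:N}
N=-\tfrac12F''(U_+)(u,u)+\dot\delta u+O\big(|u||u_x|+|u|^3+e^{-\theta|x|}|u|^2\big).
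\end{equation}
Testing \eqref{eq:pert} against $\vartheta$ gives $|\dot\delta|\lesssim\|u\|_{L^\infty(\operatorname{supp}\vartheta)}$. By continuity, it suffices to prove the asserted bounds on any interval $[0,t_*]$ on which $|u|_{10}\le\eps^{1/2}\jb{t}^{-1/2+\sigma}$. On such an interval,
\begin{equation}\label{eq:Nbd}
|N|_8\lesssim\eps\jb{t}^{-1+2\sigma}.
\end{equation}

\noindent\textbf{Step 2} (Free waves).
Let $\lambda_j$ be the eigenvalues of $F'(U_+)$, with dual bases $l_j,r_j$ of left and right eigenvectors. The numbers $\beta_j=l_jB(U_+)r_j$ are positive by (H1) and (H3). Set
\begin{gather*}
L_+=-F'(U_+)\partial_x+B(U_+)\partial_x^2,\qquad L_j=-\lambda_j\partial_x+\beta_j\partial_x^2,\\
G_+(t)=e^{tL_+},\qquad G_j(t)=e^{tL_j},\qquad D_j=\partial_t-L_j.
\end{gather*}
Call $j$ \emph{incoming} if $\lambda_j<0$, and \emph{outgoing} otherwise.

We describe each construction on the right of the shock. For the left side, we apply the same construction to $U(t,-x)$, which solves \eqref{eq:CL} with flux $-F$ and has shift $-\delta$. There are thus $2n$ indices, and we write $j\sim k$ if $j$ and $k$ are distinct and belong to the same side. Sums involving $r_j$ run over one side, whereas $\sum_{\inc}$ runs over the incoming indices of both sides.

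Fix $\gamma\in(0,\theta/4]$ so small that Lemma \ref{lem:damp} applies and $\beta_j\gamma<|\lambda_j|$ for all $j$. The operators $G_j(t)$ are positive, and for some $\eta>0$,
\begin{equation}\label{eq:barrier}
G_j(t)e^{\pm\gamma x}\le e^{-\eta t}e^{\pm\gamma x},\qquad\text{where $\pm$ is the sign of $\lambda_j$.}
\end{equation}

Let $\Phi_0(x)=\int_{-\infty}^x\chi u(0)$. By the hypothesis on the primitive, $|\Phi_0|_8\lesssim\eps$. Define
\[
z=\partial_x\big(G_+\Phi_0+G_+\star\chi N\big),\qquad\phi_j^0=G_jl_j\Phi_0+G_j\star\chi l_jN,\qquad v_j^0=\partial_x\phi_j^0.
\]
Lemma \ref{lem:kernel}(i), \eqref{eq:Nbd} and the bound $\int_0^t\jb{t-s}^{-1}\jb{s}^{-1+2\sigma}ds\lesssim\jb{t}^{-3/4}$ give
\begin{gather}
|\phi_j^0|\lesssim\eps\jb{t}^{2\sigma},\qquad|v_j^0|\lesssim\eps\jb{t}^{-\frac12+2\sigma},\label{eq:free1}\\
|\partial_xz|_1+|\partial_xv_j^0|_1+|\partial_tv_j^0|+\Big|z-\sum v_j^0r_j\Big|\lesssim\eps\jb{t}^{-3/4}.\label{eq:free2}
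\end{gather}
The size of the signal that reaches the shock is measured by
\begin{equation}\label{eq:b}
b(t)=\sum_{\inc}|v_k^0(t,0)|+\eps\jb{t}^{-3/4}\lesssim\eps\jb{t}^{-\frac12+2\sigma}.
\end{equation}
By \eqref{eq:free2}, $b(s)\lesssim\jb{t-s}^2b(t)$ for $s\le t$. Hence, for $i=1,2$ and each $\eta>0$,
\begin{equation}\label{eq:slow}
\int_0^t\big(1+(t-s)^{-1/2}\big)e^{-\eta(t-s)}b(s)^i\,ds\lesssim b(t)^i.
\end{equation}
The data and the source of $v_j^0$ vanish for $x\le-1$. So \eqref{eq:barrier} gives $|v_j^0|\lesssim\eps\jb{t}^{-3/4}e^{\gamma x}$ for outgoing $j$. Together with \eqref{eq:free2}, this shows that $|z|_2\lesssim\jb{x}b(t)$.

\smallskip
\noindent\textbf{Step 3} (The shock layer).
Let $z^-$ be the analogue of $z$ for the left side, and put
\[
\tilde u(t,x)=u(t,x)-(\chi z)(t,x)-(\chi z^-)(t,-x).
\]
Then $\tilde u(0)$ is $O(\eps)$ and supported in $[-1,1]$. The terms containing $N$ cancel outside $[-1,1]$, so that
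\[
(\partial_t-L)\tilde u=\dot\delta\,\bar U'+O\big(e^{-\theta|x|}\jb{x}b(t)\big).
\]
Smooth bounded solutions of this linear equation are unique, by the $L^2$ estimate with weight $e^{-\jb{x}}$. Thus Duhamel's formula applies. Since $L\bar U'=0$, Lemma \ref{lem:local} and \eqref{eq:slow} yield $\tilde u=c(t)\bar U'+O(e^{\gamma|x|}b(t))$ with $c(t)$ scalar. The phase condition forces $|c|\lesssim b$. Therefore $|u|\lesssim e^{\gamma|x|}b$, and Lemma \ref{lem:damp} with $y=0$ gives
\begin{equation}\label{eq:layer}
|\dot\delta|\lesssim b(t),\qquad|u|_{10}\lesssim e^{2\gamma|x|}b(t).
\end{equation}

\noindent\textbf{Step 4} (Conservation of mass).
We have $(\partial_t-L_+)(\chi u)=\partial_x(\chi N)+S$, where
\[
S=\chi\dot\delta\,\bar U'-\chi'N+\chi Lu-L_+(\chi u),\qquad|S|_8\lesssim e^{-2\gamma|x|}b(t)
\]
by \eqref{eq:layer}. With $P$ as in Lemma \ref{lem:kernel}, it follows that
\begin{equation}\label{eq:dec}
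\chi u=z+G_+\star S=\sum\big(v_j^0+G_j\star l_jS\big)r_j+\partial_x\Psi,
\end{equation}
where $\Psi=\partial_xP\Phi_0+\partial_xP\star\chi N+P\star S$. Parts (i) and (ii) of that lemma give $|\Psi|\lesssim\eps$. For incoming $k$, \eqref{eq:barrier} and \eqref{eq:slow} give
\begin{equation}\label{eq:inS}
|G_k\star l_kS|\lesssim e^{-\gamma x}b(t).
\end{equation}

Let $\calM(t)=\int_0^t\int_\R S\,dxds$, so that $\int_\R G_k\star l_kS\,dx=l_k\calM$. Apply $l_k$ to \eqref{eq:dec} and integrate over $(-\infty,-1)$, where $\chi u=0$. Since $\phi_k^0(t,-\infty)=0$, we find
\[
l_k\calM(t)=-\phi_k^0(t,0)+O(\eps)\qquad\text{for incoming }k.
\]
Let $S^-,\calM^-$ be the quantities for the left side. By \eqref{eq:pert}, $S(t,x)+S^-(t,-x)-\dot\delta\,\bar U'(x)$ is the derivative of an exponentially decaying function. Hence
\[
\calM+\calM^-=(\delta(t)-\delta(0))(U_+-U_-).
\]
By the Liu--Majda condition, this identity determines $\delta(t)-\delta(0)$ and the outgoing components of $\calM,\calM^-$ from the incoming ones. Thus
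\begin{equation}\label{eq:mass}
|\delta|+|\calM|+|\calM^-|\lesssim\eps+\sum_{\inc}|\phi_k^0(t,0)|.
\end{equation}

\noindent\textbf{Step 5} (Reduction to the model system).
Set $m_j=l_j\calM$ if $j$ is outgoing and $m_j=0$ otherwise. Define
\[
\phi_j=\phi_j^0-G_j\star(1-\chi)\dot m_j,\qquad v_j=\partial_x\phi_j=v_j^0+G_j\star\chi'\dot m_j.
\]
In particular, $\phi_k=\phi_k^0$ for incoming $k$. Let $q_j(v)=-\frac12l_jF''(U_+)(\sum v_kr_k,\sum v_kr_k)$, let $d_j=\pm\dot\delta$ according to the side, and put $\rho_j=\chi(l_jN-q_j(v)-d_jv_j)$. We claim the following.
\begin{enumerate}
\item[(M1)] $D_j\phi_j=\chi\,(q_j(v)+d_j(t)v_j)+\rho_j-(1-\chi)\dot m_j(t)$, and $|\phi_j(0,x)|\lesssim\eps$.
\item[(M2)] $|d_j|+|\dot m_j|\lesssim b$, and $|v_j|\lesssim e^{\gamma x}b$ if $j$ is outgoing.
\item[(M3)] $|\phi_j(t,x)|\lesssim\eps+\sum_{\inc}|\phi_k(t,0)|$ if $j$ is outgoing and $x\le3$.
\item[(M4)] $|v_j|\lesssim\eps\jb{t}^{-\frac12+2\sigma}$ and $|\rho_j|\lesssim\eps^2h$, where $h(t,x)=\jb{t}^{-6/5}+\jb{t}^{-9/10}\jb{x}^{-1/2}$.
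\end{enumerate}

Property (M1) holds by definition, and (M2) follows from \eqref{eq:layer}, \eqref{eq:barrier} and \eqref{eq:slow}. Since $\phi_j(t,-\infty)=-m_j(t)$, (M3) follows from (M2) and \eqref{eq:mass}.

For the first bound in (M4), it remains to estimate $G_j\star\chi'\dot m_j$. The integral over $[t/2,t]$ is handled by Lemma \ref{lem:kernel}(ii) and \eqref{eq:b}. The integral over $[0,t/2]$ equals
\[
m_j(t/2)G_j(t/2)\chi'+\int_0^{t/2}m_j(s)L_jG_j(t-s)\chi'\,ds.
\]
By the same lemma, this is $O(\jb{t}^{-1/2}\sup_{[0,t]}|m_j|)$. Finally, $|m_j|\lesssim\eps\jb{t}^{2\sigma}$ by \eqref{eq:mass} and \eqref{eq:free1}.

Next, suppose that $b\lesssim\eps\jb{t}^{-1/2+\mu}$ with $\mu\in\{\sigma,2\sigma\}$. Then
\begin{equation}\label{eq:rem}
\Big|u-\sum v_jr_j\Big|+|u_x|\lesssim\eps\jb{t}^{-\frac12+\mu}\big(\jb{t}^{-1/4}+\jb{x}^{-1/2}\big),\qquad x\ge-1.
\end{equation}
Indeed, for $|x|\le1$ we have $|u|_1+|v|\lesssim b$. For $x\ge1$, \eqref{eq:dec} gives $u_x=z_x+\partial_xG_+\star S$ and
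\[
u-\sum v_jr_j=\partial_x\Psi+\sum r_j\,G_j\star(l_jS-\chi'\dot m_j).
\]
For outgoing $j$, the function $l_jS-\chi'\dot m_j$ has mean zero, so it equals $\partial_xS_j$ with $|S_j|_8\lesssim e^{-2\gamma|x|}b$. Now \eqref{eq:rem} follows from Lemma \ref{lem:kernel}(i), (iii), \eqref{eq:free2} and \eqref{eq:inS}.

By \eqref{eq:b} we may take $\mu=2\sigma$. Then $|u|\lesssim\eps\jb{t}^{-1/2+2\sigma}$, and \eqref{eq:N} gives
\[
|\rho_j|\lesssim\eps^2\jb{t}^{-1+4\sigma}\big(\jb{t}^{-1/4}+\jb{x}^{-1/2}\big)\le\eps^2h.
\]

\noindent\textbf{Step 6} (Conclusion).
By Proposition \ref{prop:model} below, (M1)--(M4) imply that $|\phi_j|\lesssim\eps\log(2+t)$, that $|v_j|\lesssim\eps\jb{t}^{-1/2+\sigma}$ for $x\ge-1$, and that \eqref{eq:main2} holds for $v$ up to time $t_*$. The bound on $\delta$ follows from \eqref{eq:mass}. We may now take $\mu=\sigma$ in \eqref{eq:rem}, on both sides. This gives \eqref{eq:main2} up to time $t_*$, as well as $\|u\|_\infty+|\dot\delta|\lesssim\eps\jb{t}^{-1/2+\sigma}$. Lemma \ref{lem:damp}, applied for all $y$, yields \eqref{eq:main1}. For small $\eps$ this strictly improves the assumption made in Step 1, and the proof is complete.
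\end{proof}

\section{Technical results}\label{sec:tech}

The first lemma is a crude form of the Green function expansions in \cite{LZ}. We allow a loss of derivatives, which makes the proof short. Set
\[
\Gamma(t,x)=\sum_j\frac{\jb{t}^{1/2}}{\jb{t}+(x-\lambda_jt)^2}.
\]

\begin{Lemma}\label{lem:kernel}
There are convolution operators $P(t)$ with $G_+=\sum r_jG_jl_j+\partial_xP$ such that the following holds for $\calT\in\{G_+,G_j,P\}$ and $0\le k\le3$.
\begin{enumerate}
\item[(i)] If $|f|_8\le1$, then $|\partial_x^k\calT(t)f|\lesssim\jb{t}^{-k/2}$.
\item[(ii)] If $|f|_8\le e^{-\gamma|x|}$, then $|\partial_x^k\calT(t)f|\lesssim\jb{t}^{-k/2}\Gamma(t,x)$. Moreover, $\int_0^\infty\Gamma(t,x)\,dt\lesssim1$.
\item[(iii)] If $|f|_8\le e^{-\gamma|x|}\jb{t}^{-1/2+\mu}$ with $0\le\mu\le\frac12$, then
\[
|\partial_x\calT\star f|\lesssim\jb{t}^{-\frac12+\mu}\big(\jb{t}^{-1/4}+\jb{x}^{-1/2}\big).
\]
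\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathsf M(\xi)=-i\xi F'(U_+)-\xi^2B(U_+)$. Under (H1) and (H3) one has $|e^{t\mathsf M(\xi)}|\lesssim e^{-ct\xi^2/(1+\xi^2)}$, see \cite{Kaw,SK}. For small $\xi$, the eigenvalues of $\mathsf M$ are $-i\lambda_j\xi-\beta_j\xi^2+\xi^3e_j(\xi)$, with eigenprojections $\Pi_j(\xi)$. Here $e_j,\Pi_j$ are analytic and $\Pi_j(0)=r_jl_j$. The symbol of $iP(t)$ is then
\[
\sum_je^{-i\lambda_j\xi t-\beta_j\xi^2t}\Big(\frac{\Pi_j(\xi)-\Pi_j(0)}{\xi}+t\xi^2e_j(\xi)\Pi_j(\xi)\int_0^1e^{st\xi^3e_j(\xi)}ds\Big).
\]
So in all three cases, after a smooth cut-off to small $\xi$, the symbol of $\partial_x^k\calT(t)(1-\partial_x^2)^{-4}$ has the form $\sum e^{-i\lambda_j\xi t}p_j(t,\xi)$, with $|\partial_\xi^mp_j|\lesssim\jb{t}^{(m-k)/2}e^{-c\xi^2t}$ for $m\le2$. The rest of the symbol and its first two derivatives are $O(e^{-ct}\jb{\xi}^{k-6})$, since by Duhamel's formula each derivative costs at most $\jb{t}\jb{\xi}$. Integrating by parts twice in $\xi$, we obtain
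\[
|\partial_x^k\calT(t)f(x)|\lesssim\jb{t}^{-k/2}\int\Gamma(t,x-y)|f|_8(y)\,dy.
\]
This gives (i), and the pointwise bound in (ii) because $\Gamma(t,x-y)\lesssim\jb{y}^2\Gamma(t,x)$. Since $\lambda_j\ne0$, splitting the time integrals at $|x|/(2|\lambda_j|)$ and $2|x|/|\lambda_j|$ shows that
\[
\int_0^\infty\Gamma(t,x)\,dt\lesssim1,\qquad\int_0^\infty\jb{t}^{-1/2}\Gamma(t,x)\,dt\lesssim\jb{x}^{-1/2}.
\]
The second bound handles the times $s\ge t/2$ in (iii). For $s\le t/2$, use $\Gamma(t-s,x)\lesssim\jb{t}^{-1/2}$ if $s\le\sqrt t$, and the first bound otherwise. These times contribute $O(\jb{t}^{-3/4+\mu/2})$.
\end{proof}

\begin{Lemma}\label{lem:local}
For each $\gamma>0$ there is $\eta>0$ such that, if $|f|\le e^{-2\gamma|x|}$, then
\[
\big|e^{tL}f(x)-c_f(t)\bar U'(x)\big|\lesssim(1+t^{-1/2})e^{-\eta t+\gamma|x|}
\]
for a bounded scalar function $c_f$ depending linearly on $f$.
\end{Lemma}

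\begin{proof}
We quote the Green function bounds of \cite{MZ1}, in the form of \cite[Proposition 3.1]{RZ}. The kernel of $e^{tL}$ is $H+\bar U'(x)e(y,t)+\tilde G(x,t;y)$. Here $H$ is a finite sum of transported Dirac masses with weights $O(e^{-ct})$, and $e$ is bounded. The function $|\tilde G|$ is bounded by $Ce^{-c(|x-y|+t)}$ plus finitely many terms
\[
Ct^{-1/2}\exp\big(-c(x-\lambda t+ay)^2/t\big),
\]
where $a$ is a constant and $\lambda$ is an eigenvalue of $F'(U_\pm)$. The quantity $(x-\lambda t+ay)^2/t$ is nonnegative and at least $\lambda^2t-C(|x|+|y|)$. It is therefore at least any small multiple of the latter. As $\lambda\neq0$, we get $|\tilde G|\lesssim(1+t^{-1/2})e^{-\eta t+\gamma|x|+\gamma|y|}$, and it remains to integrate in $y$.
\end{proof}

The last lemma is the damping estimate of \cite{MZ2} with a weight inserted. We repeat the argument to show where the weight enters.

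\begin{Lemma}\label{lem:damp}
Let $\gamma,\zeta>0$ be small enough. Suppose that $u$ solves \eqref{eq:pert} and $|u|_{10}+|\dot\delta|\le\zeta$. Then, for $\varpi(x)=e^{-4\gamma\jb{x-y}}$ and uniformly in $y$,
\[
\int\varpi|u(t)|_{11}^2\,dx\lesssim e^{-ct}\|u(0)\|_{H^{11}_{\ul}}^2+\int_0^te^{-c(t-s)}\Big(\int\varpi|u(s)|^2\,dx+\dot\delta(s)^2\Big)ds.
\]
\end{Lemma}

\begin{proof}
Write $W=W(\bar U+u)$ and $Y=W-W(\bar U)$, so that $|Y|_k\approx|u|_k$ for $k\le11$. Put $X=\partial_x^{10}Y$, $Z=\partial_xX$, $\mathsf A=(A^0)^{-1}A$, $\mathsf B=(A^0)^{-1}\tilde B$ and $e(x)=e^{-\theta\jb{x}}$. Differentiating the equation in (H1) gives
\begin{align*}
X_t+(\mathsf A-\dot\delta)Z&=\mathsf BZ_x+R_0,\\
Z_t+(\mathsf A-\dot\delta)Z_x&=(\mathsf BZ_x)_x+R_1+\partial_x(0,R_0^{II}),
\end{align*}
with $|R_0|+|R_1|\lesssim(e+\zeta)|Z|+|Y|_{10}+|\dot\delta|$. The computations below are justified by mollification. We abbreviate
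\[
\mathcal L=\int\varpi\big(|Z^{II}|^2+|Y|_{10}^2+\dot\delta^2\big),\qquad\calD=\int\varpi\big(|Z_x^{II}|^2+e|Z|^2\big).
\]

By (H2), $\pm A_{11}$ is positive definite for one choice of sign. Let $\alpha$ solve $\alpha'=\mp\Lambda e\alpha$ with $\alpha(0)=1$; it is bounded above and below. We differentiate $\calE_1=\int\alpha\varpi A^0Z\cdot Z$ and integrate by parts. The viscosity contributes $-c\alpha\varpi|Z^{II}_x|^2$, and the block $A_{11}$ contributes $-c\Lambda\alpha\varpi e|Z^I|^2$. The off-diagonal blocks leave $(A_{21}^T-A_{12})Z_x^{II}\cdot Z^I$, whose coefficient is $O(e+\zeta)$ since $A(W_\pm)$ is symmetric. Apart from the two negative terms, the integrand is thus at most $\alpha\varpi$ times
\[
Ce|Z|\big(|Z|+|Z_x^{II}|\big)+C_\Lambda\big((\zeta+\gamma)|Z|+|Z^{II}|+|Y|_{10}+|\dot\delta|\big)\big(|Z|+|Z^{II}_x|\big),
\]
with $C$ independent of $\Lambda$. We fix $\Lambda$ large. For any $\eta>0$ and small $\gamma,\zeta$, we get
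\[
\dot\calE_1+c\calD\le\eta\int\varpi|Z|^2+C_\eta\mathcal L.
\]

By \cite{SK}, there are skew-symmetric matrices $K_\pm$ such that $K_\pm\mathsf A(W_\pm)+\tilde B(W_\pm)$ has positive definite symmetric part. Let $K=\chi K_++(1-\chi)K_-$ and $\calE_2=-\int\varpi KZ\cdot X$. Then
\[
\dot\calE_2=2\int\varpi KX_t\cdot Z+\int(\varpi K)_xX_t\cdot X\le-c\int\varpi|Z|^2+C\calD+C\mathcal L.
\]
Choose $\nu$ small, then $\eta\ll\nu$, and set $\calE=\calE_1+\nu\calE_2+C_1\int\varpi|Y|^2$. By interpolation, $\calE\approx\int\varpi|Y|_{11}^2$ for $C_1$ large. The derivative of the last term of $\calE$ is $O(\mathcal L)$. Again by interpolation, $\mathcal L$ is at most an arbitrarily small multiple of $\calD+\int\varpi|Z|^2$ plus $C\int\varpi(|Y|^2+\dot\delta^2)$. Hence $\dot\calE+c\calE\lesssim\int\varpi|Y|^2+\dot\delta^2$, which gives the claim.
\end{proof}

\section{Comments}

The exponent $\frac12$ in \eqref{eq:main1} cannot be raised, since integrable perturbations already produce diffusion waves of size $t^{-1/2}$ \cite{Liu}. We do not know whether one can take $\sigma=0$. The Carleson estimate \eqref{eq:main2} has no such loss.

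In contrast with the periodic results \cite{XYY,HY,YY}, the theorem gives no limiting shift. There need not be one, even for Burgers' equation \cite{Sc}. We do not know whether the shift stays bounded for systems.

The condition on the primitive cannot be relaxed by much. The obstruction is a three-wave resonance of the kind described in \cite{MR}.

\begin{Prop}
There are a system with $B=I$, a profile $\bar U$ satisfying (H1)--(H4), and $c_0>0$ with the following property. For all $\eps,\mu>0$, there is a smooth periodic $u_0$ of mean zero with
\[
\|u_0\|_{H^{11}_{\ul}}\le\eps,\qquad\Big|\int_x^{x+\ell}u_0\Big|\le\eps\log^{1+\mu}(2+\ell)\quad(x\in\R,\ \ell>0),
\]
such that, at some time, the solution with data $\bar U+u_0$ is at $L^\infty$ distance at least $c_0$ from every translate of $\bar U$.
\end{Prop}

\begin{proof}
Take $U=(w,\alpha,p,q)$ and
\[
F(U)=\big(\tfrac12w^2,\ 3\alpha,\ 4p+\alpha q,\ 2q+\alpha p\big),\qquad\bar U=(-\tanh(x/2),0,0,0).
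\]
The linearised operator is the direct sum of the one for the Burgers shock and three convected heat operators with nonzero speeds. So (H1)--(H4) hold. We leave $w$ unperturbed. For small $k>0$, we use $k(x-3t)$ and $kt$ as new variables, and we take
\[
\alpha=A(t)\cos2x,\qquad A(t)=ae^{-4kt},\qquad a=10k\log(1/k).
\]
The remaining equations are linear:
\[
p_t+p_x+(\alpha q)_x=kp_{xx},\qquad q_t-q_x+(\alpha p)_x=kq_{xx}.
\]
Let $\Theta(t)=\frac12\int_0^tA$. On $\R/2\pi\mathbb Z$ we have $\frac12\frac d{dt}\int(p^2+q^2)\le-\int\alpha_xpq$. So the propagator from time $s$ to time $t$ has $L^2$ norm at most $e^{2\Theta(t)-2\Theta(s)}$. A direct computation shows that
\[
e^{\Theta-kt}\Big(\cos(x-t)-\tfrac38A\sin(3x+t),\ \ \sin(x+t)+\tfrac38A\cos(3x-t)\Big)
\]
solves the system up to an error $O(aAe^\Theta)$. By Duhamel's formula, it is within $O(ae^{2\Theta})$ of the exact solution with the same data. Multiplying these data by $a$, we obtain a solution with
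\[
\|(p,q)(t)\|_{L^2}\ge c\,ae^{\Theta}-C(ae^{\Theta})^2,\qquad t\le1/k.
\]
Since $\Theta(1/k)\ge\log(1/k)\ge\log(1/a)$, the quantity $ae^\Theta$ takes every value in $[a,1]$. Choosing a small fixed value gives the lower bound $c_0$.

In the original variables, $\|u_0\|_{H^{11}_{\ul}}\lesssim a$ and $|\int_x^{x+\ell}u_0|\lesssim a\min(\ell,1/k)$. The latter is $O(\sqrt k\log(1/k))$ for $\ell\le k^{-1/2}$, and $O(\log\ell)$ for larger $\ell$. It remains to take $k$ small.
\end{proof}

\section{The model system}\label{sec:model}

We now prove the nonlinear estimates used in Step 6. Only (M1)--(M4) are needed. Recall that $q_j$ is a quadratic form in the waves of the same side as $j$, that $m_j=0$ for incoming $j$, and that $b=\sum_{\inc}|v_k(t,0)|+\eps\jb{t}^{-3/4}$. All speeds are nonzero, and $\lambda_j\ne\lambda_k$ if $j\sim k$. The functions $\phi_j$, and those of their derivatives that occur below, are bounded on $[0,t_*]\times\R$.

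\subsection{The Carleson norm and the main estimate}

Let $\omega_{T,y}(x)=(1+(x-y)^2/T^2)^{-1}$. For $T\le R$, one has
\begin{equation}\label{eq:weights}
\omega_{R,z}(x)\approx\frac1T\int\omega_{R,z}(y)\,\omega_{T,y}(x)^i\,dy,\qquad i=1,2.
\end{equation}
The lower bound comes from $|x-y|\le T$, and the upper bound from the semigroup property of the Poisson kernel. With $R_*=\min(R,t_*)$, define
\[
\calK=\sup_{R\ge1,\,y}\frac1R\int_0^{R_*}\!\!\int|v|^2\omega_{R,y}\,dxdt+\sup_{t\le t_*,\,y}\int|v(t)|^2\omega_{\jb{t},y}\,dx.
\]

\begin{Prop}\label{prop:model}
Assume (M1)--(M4) on $[0,t_*]$, with $\sigma\le1/100$. If $\eps$ is small enough, then
\begin{gather}
\calK\lesssim\eps^2,\qquad|\phi_j(t,x)|\lesssim\eps\log(2+t),\label{eq:model1}\\
|v_j(t,x)|\lesssim\eps\jb{t}^{-\frac12+\sigma}\qquad\text{for }x\ge-1.\label{eq:model2}
\end{gather}
\end{Prop}

The quantity $\calK$ is continuous in $t_*$ and is $O(\eps^2)$ at $t_*=0$. So we may assume throughout that
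\begin{equation}\label{eq:boot}
\calK\le\eps^{3/2}.
\end{equation}
In error terms we only use (M4) in the form $|v|+b\lesssim\eps\jb{t}^{-0.48}$, $|\rho|\lesssim\eps^2h$.

We first estimate the interaction of two waves with different speeds. We then use this to propagate local $L^2$ and $L^4$ bounds over one dyadic time interval. Summing the $L^2$ bounds over these intervals leads to \eqref{eq:model1}, and the $L^4$ bounds lead to \eqref{eq:model2}.

\subsection{Transversal interactions}

Let $T\ge1$ and $\omega=\omega_{T,y}$, and let $J=[t_0,t_1]$ have length at most $T$. Double integrals are taken over $J\times\R$. Consider bounded functions satisfying
\begin{equation}\label{eq:sub}
D_j\varrho+\mathsf d\le s+\partial_xf,\qquad\varrho,\mathsf d,s\ge0,
\end{equation}
and associate with them
\[
M=\int\varrho(t_0)\omega+\iint\big(s+|f|/T\big)\omega,\qquad\tilde f=|f|+\varrho/T.
\]
The following is a weighted variant of \cite[Lemma 7.1]{BB}.

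\begin{Lemma}\label{lem:trans}
(i) One has $\sup_J\int\varrho\omega+\iint\mathsf d\,\omega\lesssim M$.

(ii) For fixed $\lambda\ne\lambda_j$,
\[
\sup_z\int_J(\varrho\omega)(t,z+\lambda t)\,dt\lesssim M+\sup_z\int_J(\tilde f\omega)(t,z+\lambda t)\,dt.
\]

(iii) Let $\varrho_1$ satisfy \eqref{eq:sub} for an index $k$ with $\lambda_k\ne\lambda_j$, with associated quantities $M_1,\tilde f_1$. Then
\[
\iint\varrho\varrho_1\omega^2\lesssim MM_1+\|\tilde f\omega\|_{L^1}\|\varrho_1\|_\infty+TM\|\tilde f_1\|_\infty.
\]
\end{Lemma}

\begin{proof}
We have $D_j(\varrho\omega)+\mathsf d\,\omega\le\bar s+\partial_x\bar f$, where
\[
\bar s=s\omega+C(|f|+\varrho)\omega/T,\qquad\bar f=f\omega-2\beta_j\varrho\omega'=O(\tilde f\omega).
\]
Integration in $x$ and Gronwall's lemma give (i) and $\iint\bar s\lesssim M$.

For (iii), let $\nu=\lambda_k-\lambda_j$, $\beta=\beta_j+\beta_k$ and $Q(x)=\min(1,e^{\nu x/\beta})$. Then $0\le Q\le1$, $\|Q'\|_{L^1}=1$, and $\beta Q''-\nu Q'$ is $-|\nu|$ times the Dirac mass at $0$. Consider
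\[
\mathcal Q(t)=\int_{\R^2}Q(x-x')(\varrho\omega)(t,x)(\varrho_1\omega)(t,x')\,dxdx',
\]
so that $0\le\mathcal Q\lesssim MM_1$. Differentiating and using (i), we get
\[
\dot{\mathcal Q}+|\nu|\int\varrho\varrho_1\omega^2\lesssim M_1\int\bar s+M\int\bar s_1+\|\varrho_1\|_\infty\int|\bar f|+M\|\bar f_1\|_\infty.
\]
Integration over $J$ proves (iii). For (ii), replace $\varrho_1\omega$ by the Dirac mass at $z+\lambda t$, and $(\lambda_k,\beta_k)$ by $(\lambda,0)$. The term containing $\bar f$ is then at most $\int|Q'(x)|\int_J|\bar f(t,x+z+\lambda t)|\,dtdx$.
\end{proof}

\subsection{The energy estimates}

For $p\in\{2,4\}$ and $1\le T\le t_*$, set
\[
\tau_p=\eps^pT^{\frac45-\frac p2},\qquad E_p(T,y)=\tau_p+\frac1T\int_{T/4}^{T/2}\!\int|v|^p\omega_{T,y}\,dxdt.
\]

\begin{Lemma}\label{lem:energy}
On $J=[T/2,T]$, the function $\varrho=v_j^p$ satisfies \eqref{eq:sub} with $\mathsf d=\beta_jv_j^{p-2}(\partial_xv_j)^2$. Moreover, for every $y$,
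\[
M\lesssim E_p(T,y),\qquad\tilde f\lesssim\eps^pT^{-\frac p2-\frac3{10}}.
\]
\end{Lemma}

\begin{proof}
We work with $t\in[T/4,T]$, and put
\[
\calD_p=\sum_kv_k^{p-2}(\partial_xv_k)^2,\qquad I_p=\sum_{k\sim l}v_k^pv_l^2,\qquad e_p=|v|^{p-2}|\rho|^2+\chi'(|v|+b)^{p+1}.
\]
By (M1), $D_jv_j=\partial_xN_j+\chi'\dot m_j$ with $N_j=\chi(q_j+d_jv_j)+\rho_j$. Thus
\[
D_jv_j^p+p(p-1)v_j^{p-2}\,\partial_xv_j\,(\beta_j\partial_xv_j+N_j)=\partial_x(pv_j^{p-1}N_j)+pv_j^{p-1}\chi'\dot m_j.
\]
We examine the contribution of each term of $N_j$ to $v_j^{p-2}\partial_xv_j\,N_j$.
\begin{itemize}
\item The terms $v_j^2$ and $d_jv_j$ give $\chi$ times a derivative, hence a derivative plus $O(e_p)$.
\item If $p=2$, a term $v_k^2$ with $k\sim j$ is first rewritten by means of $v_k^2\partial_xv_j=\partial_x(v_jv_k^2)-2v_jv_k\partial_xv_k$.
\item All remaining terms are bounded by $C\calD_p^{1/2}(I_p+e_p)^{1/2}$. For $p=4$ this uses that $v_j^2v_k^2v_l^2\le I_4$ for indices of one side that are not all equal.
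\end{itemize}
By (M2), it follows that for any $\eta\in(0,1)$,
\begin{equation}\label{eq:vp}
D_jv_j^p+\beta_jv_j^{p-2}(\partial_xv_j)^2\le\eta\calD_p+C_\eta(I_p+e_p)+C\one_{\{\lambda_j>0\}}\chi'b^p+\partial_xf,
\end{equation}
with $|f|\lesssim|v|^{p-1}(|v|^2+b|v|+|\rho|)$. Now (M4) gives the bound on $\tilde f$. Since $\iint h^2\omega\lesssim T^{-2/5}$, it also gives $\iint(e_p+|f|/T)\omega\lesssim\tau_p$.

Fix $t_0\in[T/4,T/2]$ and $t_1\in[t_0,T]$. With integrals over $[t_0,t_1]\times\R$, define
\[
H_p(y)=\tau_p+\int|v(t_0)|^p\omega+\iint I_p\omega,\qquad F_p(y)=H_p(y)+\iint(\calD_p+\chi'b^p)\omega.
\]
Apply Lemma \ref{lem:trans}(ii) with $\lambda=0$ to the incoming waves, for which the term $\chi'b^p$ is absent from \eqref{eq:vp}. This yields
\[
\iint\chi'b^p\omega\lesssim\eta\iint\calD_p\omega+C_\eta H_p.
\]
By Lemma \ref{lem:trans}(i), summed over all $j$, the same bound holds for $\iint\calD_p\omega$. We fix $\eta$ small, and conclude that $M\lesssim F_p\lesssim H_p$ for each $v_j^p$.

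Let $F_2^*=\sup_yF_2(y)$. Lemma \ref{lem:trans}(iii) and the bounds on $\tilde f$ and $v$ give
\[
\iint I_p\omega^2\lesssim F_pF_2+\eps^2\tau_p+\eps^2F_p\lesssim(F_2^*+\eps^2)F_p(y).
\]
Averaging in $y$ by means of \eqref{eq:weights}, with $R=T$, replaces $\omega^2$ by $\omega$ on the left. It changes the right-hand side only by a bounded factor, because $F_p(y)-\tau_p$ is the integral of $\omega_{T,y}$ against a positive measure. Hence
\[
F_p(y)\lesssim\tau_p+\int|v(t_0)|^p\omega+(F_2^*+\eps^2)F_p(y).
\]
For $p=2$, \eqref{eq:boot} gives $F_2^*\lesssim\eps^{3/2}+(F_2^*)^2$. By continuity in $t_1$, starting from $t_1=t_0$, we get $F_2^*\lesssim\eps^{3/2}$ up to $t_1=T$. We can then absorb the last term for both values of $p$. On $[T/2,T]$ this gives $M\lesssim\tau_p+\int|v(t_0)|^p\omega$, and it remains to average over $t_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:model}: The Carleson bound}

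For incoming $j$, let $\kappa_j=1/\eps$ and $\chi_j=1$. For outgoing $j$, let $\kappa_j=c_1/\eps$ and $\chi_j=\chi(\cdot-2)$. By (M3), we can fix $c_1>0$ so small that for outgoing $j$ and $x\le3$,
\begin{equation}\label{eq:coshbd}
\cosh(\kappa_j\phi_j(t,x))\lesssim\sum_{\inc}\cosh(\kappa_k\phi_k(t,0)).
\end{equation}
Set $g_j=\chi_j\cosh(\kappa_j\phi_j)$, so that $g_j(0,x)\lesssim1$. We have
\[
D_j\cosh(\kappa_j\phi_j)+\beta_j\kappa_j^2v_j^2\cosh(\kappa_j\phi_j)=\kappa_j\sinh(\kappa_j\phi_j)D_j\phi_j,
\]
and $|q_j|\lesssim v_j^2+\sum_{k\sim j}v_k^2$. Since $\kappa_j$ is large, the term $v_j^2$ is absorbed on the left. The drift term equals $\chi d_j\partial_x\cosh(\kappa_j\phi_j)$. For outgoing $j$, the function $1-\chi$ vanishes on the support of $\chi_j$, and the terms with derivatives of $\chi_j$ are controlled by \eqref{eq:coshbd} because $\kappa_j|v_j|\lesssim1$. We arrive at
\begin{equation}\label{eq:g}
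D_jg_j+c\,\eps^{-2}v_j^2g_j\le s_j+\partial_x(\chi d_jg_j),
\end{equation}
where
\[
s_j=CV_jg_j+C\one_{\{\lambda_j>0\}}\one_{[1,3]}(x)\sum_{\inc}g_k(t,0),\qquad V_j=\frac1\eps\sum_{k\sim j}v_k^2+\eps h+\chi'b.
\]

Let $T_0$ be a large constant, and define the finite numbers
\[
\calG_j=1+\sup_{R\ge T_0,\,z}\frac1R\int_0^{R_*}\!\!\int s_j\,\omega_{R,z}\,dxdt.
\]
Apply Lemma \ref{lem:trans}(i), (ii) to \eqref{eq:g} on $[0,R_*]$, with the weight $\omega_{R,z}$. Here $\tilde f\lesssim(\eps+1/T_0)g_j$, so the terms containing $f$ and $\tilde f$ can be absorbed. For all $t\le R_*$ and all $x$, we obtain
\begin{equation}\label{eq:gmass}
\int g_j(t)\omega_{R,z}+\frac1{\eps^2}\int_0^{R_*}\!\!\int v_j^2g_j\omega_{R,z}+\omega_{R,z}(x)\int_0^{R_*}g_j(t',x)\,dt'\lesssim\calG_jR.
\end{equation}
Our aim is to show that $\calG_j\lesssim1$.

Let $T_0\le T\le t_*$. On $[T/2,T]$ and with the weight $\omega_{T,y}$, the function $g_j$ has $M\lesssim\calG_jT$ and $\|\tilde f\omega\|_{L^1}\lesssim T^{0.52}M$. For $k\sim j$, Lemma \ref{lem:trans}(iii) and Lemma \ref{lem:energy} give
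\[
\int_{T/2}^T\int v_k^2g_j\,\omega_{T,y}^2\lesssim\calG_jT\big(E_2(T,y)+\eps^2T^{-0.44}+\eps^2T^{-0.3}\big).
\]
By the first and third terms of \eqref{eq:gmass}, and since $\int\jb{x}^{-1/2}\omega_{T,y}\lesssim T^{1/2}$, we also have
\[
\int_{T/2}^T\int(\eps h+\chi'b)g_j\,\omega_{T,y}^2\lesssim\eps T^{-1/5}\calG_jT.
\]
As $E_2(T,y)\ge\eps^2T^{-1/5}$, these two bounds combine to
\[
\int_{T/2}^T\int V_jg_j\,\omega_{T,y}^2\lesssim\eps^{-1}\calG_j\,T\,E_2(T,y).
\]
For $R\ge T$, multiply by $\omega_{R,z}(y)/T$ and integrate in $y$. By \eqref{eq:weights},
\[
\int_{T/2}^T\int V_jg_j\,\omega_{R,z}\lesssim\frac{\calG_j}\eps\Big(\int_{T/4}^{T/2}\!\int|v|^2\omega_{R,z}+\eps^2T^{-1/5}R\Big).
\]
We sum this over all $T=2^{-i}R_*\ge T_0$, $i\ge0$. The integrals on the right are over disjoint time intervals, so by \eqref{eq:boot} their sum is at most $\eps^{3/2}R$. This is where the Carleson norm prevents a logarithmic loss. For $t\le T_0$ we simply use $V_j\lesssim\eps$ and \eqref{eq:gmass}. Altogether,
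\[
\int_0^{R_*}\!\!\int V_jg_j\,\omega_{R,z}\lesssim\eps^{1/2}\calG_jR.
\]
For incoming $j$, this gives $\calG_j\lesssim1+\eps^{1/2}\calG_j$, hence $\calG_j\lesssim1$. For outgoing $j$, the second term of $s_j$ adds $C\sum_{\inc}\calG_k$, by \eqref{eq:gmass} at $x=0$. So $\calG_j\lesssim1$ in this case too.

Now $g_j\ge1$, except when $j$ is outgoing and $x\le3$, where $|v_j|\lesssim\eps e^{\gamma x}$. Thus \eqref{eq:gmass} shows that the first term of $\calK$ is $O(\eps^2)$. In particular, $E_2(T,y)\lesssim\eps^2$. By Lemmas \ref{lem:energy} and \ref{lem:trans}(i), the second term of $\calK$ is $O(\eps^2)$ as well; for $t\le1$ this is clear from (M4).

Finally, the functions $\kappa_j\phi_j$ are uniformly Lipschitz in $x$. So the first term of \eqref{eq:gmass}, with $R=\max(t,T_0)$, gives $\cosh(\kappa_j\phi_j(t,z))\lesssim\jb{t}$ wherever $\chi_j(z)=1$. Together with (M3), this proves \eqref{eq:model1}.

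\subsection{Proof of Proposition \ref{prop:model}: The pointwise bound}

Let $2\le T\le t_*$ and $\omega=\omega_{T,y}$. From $\int v_j^4\omega=-\int\phi_j\partial_x(v_j^3\omega)$ and the Cauchy--Schwarz inequality, we get
\[
\int v_j^4\omega\lesssim\|\phi_j\|_\infty^2\int\big((\partial_xv_j)^2+T^{-2}v_j^2\big)\omega.
\]
Integrate over $[T/4,T/2]$, and use \eqref{eq:model1} and Lemmas \ref{lem:energy} and \ref{lem:trans}(i) at the scale $T/2$. This gives $E_4(T,y)\lesssim\eps^4T^{-1}\log^2T$. By Lemma \ref{lem:trans}(ii), for $k\sim j$ and all $z$,
\begin{equation}\label{eq:L4}
\int_{T/2}^T\big(v_k(t,z+\lambda_jt)^4+b(t)^4\big)\,dt\lesssim\eps^4T^{-1}\log^2T.
\end{equation}

We now remove the self-interaction of the $j$-th wave by the Cole--Hopf transform. Let $a_j$ be the coefficient of $v_j^2$ in $q_j$, and set
\[
\psi=\int_0^{\phi_j}e^{a_js/\beta_j}\,ds,\qquad w=e^{a_j\phi_j/\beta_j}.
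\]
Then $\partial_x\psi=wv_j$. By \eqref{eq:model1}, $w^{\pm1}\lesssim T^{C\eps}$ and $|\psi|\lesssim\eps T^{C\eps}\log T$ for $t\le T$. Moreover,
\begin{equation}\label{eq:psi}
D_j\psi=w\Big(\chi\,(q_j-a_jv_j^2+d_jv_j)+\rho_j-(1-\chi)a_jv_j^2-(1-\chi)\dot m_j\Big).
\end{equation}
Let $X=\sup\{\jb{t}^{1/2-\sigma}|v(t,x)|:t\le t_*,\ x\ge-1\}$, which is finite. We estimate $\partial_x\psi(T,x)$ for $x\ge-1$ by Duhamel's formula on $[T-\tau,T]$, where $\tau=T^{1-\sigma}/2$. In the list below we omit the factor $T^{C\eps}$.

The kernel of $G_j(t)$ is $K(t,x-\lambda_jt)$, with $K$ a heat kernel. One has $\|\partial_zK(\cdot,z)\|_{L^{4/3}(0,\tau)}\lesssim|z|^{-1/2}e^{-cz^2/\tau}$. By H\"older's inequality in time, a source $f$ therefore contributes at most
\begin{equation}\label{eq:lines}
C\tau^{1/4}\sup_z\|f(t,z+\lambda_jt)\|_{L^4_t(T/2,T)}.
\end{equation}

\begin{itemize}
\item The data at time $T-\tau$ contribute $O(\eps\tau^{-1/2}\log T)=O(\eps T^{-1/2+\sigma/2}\log T)$.
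\item The first term in \eqref{eq:psi} is bounded by $CXT^{-1/2+\sigma}(b+\sum_{k\sim j}|v_k|)$. By \eqref{eq:L4} and \eqref{eq:lines}, it contributes $O(\eps XT^{-1/2+3\sigma/4}\log T)$.
\item Since $\lambda_j\ne0$ and $\jb{x}^{-1/2}\in L^4$, the term $\rho_j$ contributes $O(\eps^2T^{-13/20})$ by \eqref{eq:lines}.
\item For outgoing $j$, the third term is $O(\eps^2h)$ by (M2), and is treated like $\rho_j$. For incoming $j$ and $x\ge-1$, we have $\int_{-\infty}^1|\partial_xK(t,x-x'-\lambda_jt)|\,dx'\lesssim t^{-1/2}e^{-ct}$. So this term contributes $O(\eps^2T^{-0.96})$.
\item The last term occurs only for outgoing $j$. By (M2), $|\partial_x(w(1-\chi))|\lesssim T^{C\eps}e^{-\gamma|x|}$. Also $\int_0^\infty G_j(t)e^{-\gamma\jb{x}}\,dt\lesssim1$ by Lemma \ref{lem:kernel}(ii). Letting the derivative fall on the source, we get the contribution $O(\sup_{[T/2,T]}b)$.
\end{itemize}

Take $\eps$ small compared with $\sigma$, and recall that $|v|\lesssim\eps$ for $t\le2$. For incoming $j$ and $x\ge-1$ we obtain
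\[
|v_j(t,x)|\lesssim\eps(1+X)\jb{t}^{-\frac12+\frac78\sigma},
\]
and hence the same bound for $b$. Inserting it in the last item gives $|v_j|\lesssim\eps(1+X)\jb{t}^{-1/2+\sigma}$ for outgoing $j$. Thus $X\lesssim\eps(1+X)$, which proves \eqref{eq:model2}. \qed

\end{document}
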